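\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Out}{\mathsf{Out}}
\newcommand{\In}{\mathsf{In}}
\newcommand{\En}{\mathsf{En}}
\newcommand{\Ex}{\mathsf{Ex}}
\newcommand{\tw}{\mathsf{tw}}

\title{Optimal quasipartitions for directed graphs of bounded treewidth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
M\'emoli, Sidiropoulos and Sridhar showed that $n$-vertex directed graphs of treewidth $t$ admit $O(t\log n)$-Lipschitz random quasipartitions. We determine the optimal Lipschitz constant for every fixed $t$. It is
\[
\Theta\bigl(\log n/\log^{(\lceil t/2\rceil)}n\bigr),
\]
where $\log^{(j)}$ is the $j$-fold iterated logarithm. This is also the integrality gap of Directed Multicut on these graphs, and we obtain a matching approximation algorithm. As a step in the proof, we improve the Lipschitz constant for pathwidth $t$ from $2^{O(t^2)}$ to $O(t^6)$.

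For random embeddings into quasiultrametrics we give distortion $O(t\log n)$, which is optimal for fixed $t$. Finally, we construct planar acyclic graphs of treewidth $3$ whose flow-cut gap is at least $\frac12\log_2 n$. This matches the upper bound of An and Filtser, and shows that the directed analogue of the Gupta--Newman--Rabinovich--Sinclair conjecture is false.
\end{abstract}

\section{Introduction}

Random partitions are a basic tool for embedding metric spaces and for rounding cut relaxations \cite{Bartal}. Their directed counterpart was introduced by M\'emoli, Sidiropoulos and Sridhar \cite{MSS}. Let $G$ be a directed graph with positive edge lengths $\ell$, and let $d$ be its shortest-path quasimetric, which may take the value $\infty$. A \emph{quasipartition} is a reflexive and transitive relation on $V(G)$. A random quasipartition $\Pi$ is \emph{$r$-bounded} and \emph{$\beta$-Lipschitz} if it satisfies the following two conditions, respectively.
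\begin{description}
\item{(Q1)} $d(a,b)\le r$ for all $(a,b)\in\Pi$.
\item{(Q2)} $\Pr[(a,b)\notin\Pi]\le\beta\, d(a,b)/r$ for all $a,b\in V(G)$.
\end{description}
Treewidth, pathwidth and planarity refer to the underlying undirected graph. Let $\beta(t,n)$ be the least $\beta$ such that every graph of treewidth at most $t$ on at most $n$ vertices admits such a $\Pi$ for every $r>0$. Logarithms are in base $2$. We write $\log^{(j)}$ for the $j$-fold iterate of $x\mapsto\max\{1,\log x\}$.

\subsection{Our contributions}

\paragraph*{Random quasipartitions}
It was shown in \cite{MSS} that $\beta(t,n)=O(t\log n)$. Salmasi, Sidiropoulos and Sridhar \cite{SSS} proved that $\beta(2,n)=O(1)$, and obtained the bound $2^{O(t^2)}$ for pathwidth $t$. These are the bounds listed as best known in the recent paper of An and Filtser \cite{AF}. That paper improves the pathwidth bound for the weaker notion in which only strongly connected components must have small diameter. For undirected graphs of treewidth $t$, random partitions achieve $O(\log t)$ \cite{padded}.

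We show that for every fixed $t\geq1$,
\begin{equation}\label{eq:main}
\beta(t,n)=\Theta\left(\frac{\log n}{\log^{(\lceil t/2\rceil)}n}\right).
\end{equation}
Thus the answer is $\Theta(\log n/\log\log n)$ for $t=3,4$, it is $\Theta(\log n/\log\log\log n)$ for $t=5,6$, and so on. The case $t\le2$ is the result of \cite{SSS}. For $t\ge3$ the upper bound is Theorem~\ref{thm:tw} and the lower bound is Theorem~\ref{thm:lower}. We also show that pathwidth $t$ allows the constant $O(t^6)$ (Theorem~\ref{thm:pw}).

The algorithm of \cite{MSS} cuts a ball around every vertex of a hierarchy of separators. We start from the same idea, but remove only some of the edges on the boundary of each ball. The levels used in Lemmas~\ref{lem:pwlevels} and~\ref{lem:levels} are inspired by the factorization forests of Simon \cite{Simon} and Colcombet \cite{Colcombet}. Short paths crossing many bags are also the measure of progress in \cite{SSS,AF}.

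\paragraph*{Random embeddings}
A \emph{quasiultrametric} is a quasimetric $d^*$ with $d^*(a,c)\le\max\{d^*(a,b),d^*(b,c)\}$. A random quasiultrametric on $V(G)$ has \emph{distortion} $\alpha$ if $d^*\ge d$ always and $\mathbb{E}[d^*]\le\alpha d$. The paper \cite{MSS} achieves distortion $O(t\log^2n)$, both for quasiultrametrics and for convex combinations of 0-1 quasimetrics. An and Filtser \cite{AF} improved the corresponding flow-cut gap to $O(t\log n)$ by a finer analysis of the same balls. In the same spirit, a short argument gives distortion $O(t\log n)$ for quasiultrametrics (Theorem~\ref{thm:ultra}). We show that for fixed $t\geq3$ neither bound can be improved (Theorem~\ref{thm:gap}).

\paragraph*{Applications to cut problems on directed graphs}
Equation~\eqref{eq:main} gives the integrality gap of Directed Multicut for every fixed treewidth, together with an $o(\log n)$-approximation algorithm.

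Gupta, Newman, Rabinovich and Sinclair \cite{GNRS} conjectured that undirected graphs excluding a fixed minor have bounded flow-cut gap. Recent preprints announce this for planar graphs and for bounded treewidth \cite{OpenAI}. The directed version was posed in \cite{SSS}. For planar directed graphs the gap is $O(\log^3n)$ \cite{KS}, and for general ones it can be polynomial \cite{CK}. We answer the question of \cite{SSS} negatively: the gap is $\Omega(\log n)$ on planar acyclic graphs of treewidth $3$.

The building block of our lower bounds is a path whose edges can also be used in parallel. Essentially this graph appears as the ``bypass'' topology of Debgupta, Skutella and Warode \cite{DSW}, who show that it has gap below $2$. We apply it recursively, as is done with diamond graphs \cite{GNRS}.

\paragraph*{What remains open}
Our bounds are tight in $n$, but we do not determine the dependence on $t$. We also do not determine the flow-cut gap for treewidth $2$ with arbitrary demands.

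\section{Quasipartitions for graphs of small pathwidth}\label{sec:pw}

In this section we prove the following result, which is used in Section~\ref{sec:tw}.

\begin{theorem}\label{thm:pw}
Every directed graph of pathwidth at most $t$ admits, for every $r>0$, an $r$-bounded $O(t^6)$-Lipschitz random quasipartition.
\end{theorem}

Both of our algorithms remove random edges, and distances always refer to the original graph. A path \emph{survives} if none of its edges is removed. The \emph{span} of a path from $a$ to $b$ is $d(a,b)$. Suppose that, for any lengths, we can remove each edge $e$ with probability at most $\beta\ell(e)$ so that all surviving paths have span at most $D$. After rescaling the lengths, reachability by surviving paths is then an $r$-bounded quasipartition. It is $\beta D$-Lipschitz by a union bound along a shortest path.

For a subgraph $H$, a vertex $x$ and $R\ge0$, let
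\begin{align*}
\Out(H;x,R)&=\{(p,q)\in E(H): d(x,p)\le R<d(x,q)\},\\
\In(H;x,R)&=\{(p,q)\in E(H): d(q,x)\le R<d(p,x)\}.
\end{align*}
To \emph{cut around $x$ with radius $R$ in $H$} is to remove both sets. Afterwards, every surviving path in $H$ that starts or ends at $x$ has span at most $R$. If $R$ has density at most $\kappa$, each set contains $e$ with probability at most $\kappa\ell(e)$.

Let $B_1,\dots,B_m$ be a path decomposition with bags of size at most $s=t+1$. Assign each edge to one index whose bag contains both its ends. A \emph{position} is a pair $(i,a)$ with $a\in B_i$. We define sets of indices $L_1\supseteq L_2\supseteq\cdots$, starting from $L_1=\{1,\dots,m\}$.

A \emph{$j$-walk} is a sequence of positions with indices in $L_j$ such that, in each step from $(i,a)$ to $(i',a')$, we have $d(a,a')\le1$ and the indices $i,i'$ are equal or consecutive in $L_j$. It is \emph{bad} if the distance from its first vertex to its last exceeds $13s^4$. To form $L_{j+1}$, scan $L_j$ from left to right. Select $i$ if some bad $j$-walk has all its indices at most $i$ and larger than every previously selected index. Thus a $j$-walk that avoids $L_{j+1}$ is not bad. The \emph{level} of $i$ is the largest $j$ with $i\in L_j$.

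\begin{algorithm}[htbp]
\caption{Random edge removal in a graph of small pathwidth}\label{alg:pw}
\begin{description}
\item{Step 1.} For each index $i$, of level $j$, let $I_i$ be the closed interval between its two neighbors in $L_j$. Use $1$ or $m$ in place of a missing neighbor. Let $H_i$ consist of the edges assigned to indices in $I_i$.
\item{Step 2.} Pick $R\in[0,1]$ uniformly. For all $i$ and $x\in B_i$, cut around $x$ with radius $R$ in $H_i$.
\end{description}
\end{algorithm}

\begin{lemma}\label{lem:pwlevels}
$L_{2s+2}=\emptyset$.
\end{lemma}

\begin{proof}
A step from $(i,a)$ to $(i',a')$ is \emph{moving} if $i\ne i'$. It then crosses a \emph{gap} of $L_j$, either rightward or leftward. Take a shortest path from $a$ to $a'$. Put $z_i=a$, and for each other index $g$ from $i$ to $i'$ let $z_g$ be the last vertex of the path in $B_g$. Since bags are separators, these vertices exist and occur along the path in order. So $d(z_g,z_{g'})\le1$ whenever $g'$ follows $g$ in the direction of the step. We call $(z_g)$ the \emph{thread} of the step. Two threads \emph{meet} if they have the same vertex at some index.

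Consider a bad $j$-walk and at most $s$ given threads of each direction, all defined throughout the index range of the walk. We claim that the thread of some moving step meets no given thread of its own direction. Suppose not, and label each moving step by a given thread of its direction that it meets. By deleting loops we may assume that no position is repeated.

Traverse the walk as follows. On reaching a moving step $\sigma$, \emph{jump} to the end of the last step $\sigma'$ that has the same label and either equals $\sigma$ or crosses a gap strictly beyond that of $\sigma$, in their common direction. Following the three threads shows that a jump covers distance at most $3$.

Suppose that more than $s(s+1)$ jumps have the same label, say a rightward one. By the choice of $\sigma'$, their starting gaps move weakly to the left over time. Each gap is crossed rightward at most $s$ times. So $s+2$ of these jumps start, in chronological order, at gaps $g_1>\dots>g_{s+2}$. Between the jumps from $g_h$ and from $g_{h+1}$, some leftward jump passes over $g_{h+1}$. Two of these $s+1$ leftward jumps have the same label. The last step of the later one lies strictly to the left of the first step of the earlier one. This contradicts the choice of the end of the earlier jump.

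Hence there are at most $2s^2(s+1)$ jumps. Before, between and after them there are at most $s-1$ consecutive non-moving steps. The total distance is at most $2s^2(s+1)(s+2)+s\le13s^4$. So the walk is not bad, and the claim follows.

If $L_{2s+2}\ne\emptyset$, there is a bad $(2s+1)$-walk. Choose a step as in the claim and record its thread. For $j\ge2$, the closed interval of every gap of $L_j$ contains a bad $(j-1)$-walk. We can therefore repeat inside the chosen gap, with all recorded threads given. The recorded threads of one direction do not meet and pass through a common bag, so there are never more than $s$ of them. But the process records $2s+1$ threads, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pw}]
Each edge lies in at most three graphs $H_i$ per level. By Lemma~\ref{lem:pwlevels}, Algorithm~\ref{alg:pw} removes $e$ with probability $O(s^2)\ell(e)$.

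Lift a surviving path to a sequence of positions, in which each move either traverses an edge assigned to the current index, or changes the index by one and keeps the vertex. Let $j$ be the largest level of a visited index. From a position with index $i\in L_j$ until the next position with index in $L_j$, or until the end, the lift stays in $I_i$. So this part of the path has span at most $1$. The same holds for the part before the first such position. The positions with indices in $L_j$ thus form a $j$-walk that avoids $L_{j+1}$. The path has span at most $13s^4+2$.
\end{proof}

\section{Quasipartitions for graphs of small treewidth}\label{sec:tw}

In this section we prove the upper bound in \eqref{eq:main}.

\begin{theorem}\label{thm:tw}
For all $t\ge3$ we have $\beta(t,n)=O\bigl(t^{11}\log n/\log^{(\lceil t/2\rceil)}n\bigr)$.
\end{theorem}

We may assume that $t=2k+2$ with $k\ge1$. The idea is to divide the tree decomposition into \emph{windows}, in each of which the number of vertices drops by a factor $2^\Lambda$, and to charge an edge $t^{O(1)}$ per window on average. We fix $k$ ranges of small distances. If the distances from a separator to the edge, or from the edge to the separator, miss one of the ranges, then one small ball can replace many earlier ones. Otherwise $2k$ vertices of the separator are very close to the edge. Only two remain, and we can then make the boundaries of the relevant balls coincide.

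\subsection{Windows, gates and levels}

We use the standard elimination-tree form of treewidth. There is a rooted tree $T$ on $V(G)$ such that one end of each edge is an ancestor of the other, and $|S_v|\le t$ for all $v$. Here $T_v$ is the vertex set of the subtree of $v$, and $S_v$ is the set of vertices outside $T_v$ with a neighbor in $T_v$. The elements of $S_v$ are proper ancestors of $v$, and $S_w\subseteq S_v\cup\{v\}$ for each child $w$ of $v$. Every path of $G$ has a \emph{top} vertex, which is an ancestor of all its vertices. Let $C_v$ be the subgraph formed by the edges with an end in $T_v$.

Fix an integer $\Lambda\ge1$ and put
\[
N=2^{\Lambda+1},\qquad D=8t^2,\qquad \rho_1=\frac1{32t^2N^2}.
\]
For $i=2,\dots,k$ define
\[
m_i=N^2/\rho_{i-1},\qquad M_i=N^2m_i,\qquad \rho_i=4^{-M_i}\rho_1,\qquad J_i=(\rho_i,\rho_{i-1}].
\]
Finally let $m_{k+1}=N^2/\rho_k$, $M_{k+1}=\infty$ and $J_{k+1}=[0,\rho_k]$. The $k$ ranges $J_2,\dots,J_{k+1}$ partition $[0,\rho_1]$.

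The root of $T$ is a \emph{window root}. The \emph{window} of a window root $u$ is
\[
W=\{v\in T_u:|T_v|>2^{-\Lambda}|T_u|\}.
\]
The children of vertices of $W$ that lie outside $W$ are again window roots. An edge belongs to $C_u$ for at most $1+(\log n)/\Lambda$ window roots $u$.

For a window $W'$ with root $u'\in T_u$, put $\mu(W,W')=|T_{u'}|/|T_u|$. The windows $j$ generations below $W$ have ratios at most $2^{-j}$, and these sum to at most $1$. Hence, counting also $W'=W$,
\begin{equation}\label{eq:kraft}
\sum_{W'}\mu(W,W')^2\le2.
\end{equation}

Split each window into descending paths, called \emph{corridors}, by separating every vertex with at least two children in the window from those children. The highest vertex of a corridor is a \emph{gate}. A window has at most $2^\Lambda$ leaves and hence at most $N$ gates. Its gates form a rooted tree.

For a corridor $Q$, let $X_Q$ be the graph on $Q$ with an edge $(a,b)$ of length $d(a,b)$ whenever $a\neq b$, $d(a,b)<\infty$, and $a,b\in S_v\cup\{v\}$ for some $v\in Q$. These sets, restricted to $Q$, form a path decomposition of $X_Q$ of width at most $t$.

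We often use the following consequence of the definition of $S_v$. Suppose that $w_1,\dots,w_m$ descend in $T$, and that a path starts outside $T_{w_1}$ and ends in $S_{w_m}\cup T_{w_m}$. Then its last vertices in $S_{w_1},\dots,S_{w_m}$ exist and occur in this order, possibly with repetitions.

\begin{lemma}\label{lem:levels}
The gates of a window can be given levels in $\{1,\dots,t+1\}$ with the following property. Let $w_1,\dots,w_m$ be a descending path in the tree of gates, and let $a_i\in S_{w_i}$. Suppose that $d(a_i,a_j)\le1$ whenever $i<j$ and all gates strictly between $w_i$ and $w_j$ have smaller level than $w_i$. Then $d(a_1,a_m)\le D-3$.
\end{lemma}

\begin{proof}
Let $L_1$ be the set of all gates of the window. A \emph{$j$-chain} consists of gates $v_1,\dots,v_h$ that are consecutive members of $L_j$ on a descending path, together with vertices $b_i\in S_{v_i}$ such that $d(b_i,b_{i+1})\le1$. It is \emph{bad} if $d(b_1,b_h)>3t$. Going down the tree, put $w\in L_j$ into $L_{j+1}$ if some bad $j$-chain ends at $w$ and has no earlier gate in $L_{j+1}$. The level of $w$ is the largest $j$ with $w\in L_j$.

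As in Lemma~\ref{lem:pwlevels}, each step of a chain has a thread, with one vertex in $S_v$ for each gate $v$ that the step passes, including its ends. Suppose that the thread of every step of a chain meets one of at most $t$ given threads, defined along the whole chain. Repeatedly jump from the current step to the end of the last step that meets the same given thread. Each jump covers distance at most $3$ and each given thread is used once, so the chain is not bad.

Thus every bad chain has a step whose thread meets none of the given ones. For $j\ge2$, the gates passed by a step of a $j$-chain contain a bad $(j-1)$-chain. If $L_{t+2}\neq\emptyset$, repeating this choice gives $t+1$ threads with distinct vertices in a common set $S_v$. This is impossible, so all levels are at most $t+1$.

Now keep only those $w_i$ whose level is at least that of all earlier gates in the sequence, or at least that of all later ones. These include $w_1$ and $w_m$, and the hypothesis applies to any two consecutive ones. They form at most $2t+1$ runs of equal level. A run of level $j$ is a $j$-chain avoiding $L_{j+1}$, so it is not bad. Hence $d(a_1,a_m)\le(2t+1)(3t+1)\le D-3$, as $t\ge4$.
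\end{proof}

The \emph{scope} of a gate $w$ consists of $w$ and of the gates $w'$ below it in the same window such that all gates after $w$ on the path to $w'$, including $w'$, have smaller level than $w$. The gates whose scope contains a given gate have distinct levels, so there are at most $t+1$ of them.

\subsection{The algorithm}

For a gate $w$ and a vertex $p$, define
\begin{align*}
\tau_w(p)&=\min_{x\in S_w}\bigl(d(x,p)+d(p,x)\bigr),\\
\En_w(p)&=\{x\in S_w:\rho_1<d(x,p)\le D\},\\
\Ex_w(p)&=\{x\in S_w:\rho_1<d(p,x)\le D\},
\end{align*}
where $\min\emptyset=\infty$. If $w'$ is below $w$ and $p\in T_{w'}$, then
\begin{equation}\label{eq:mono}
\tau_{w'}(p)\le\tau_w(p).
\end{equation}
Indeed, a shortest path from $x\in S_w$ to $p$ contains some $z\in S_{w'}$, and $d(z,p)+d(p,z)\le d(z,p)+d(p,x)+d(x,z)=d(x,p)+d(p,x)$.

Let $p\in T_w$. We say that $w$ \emph{misses $J_i$ at $p$} if no $x\in S_w$ has $d(x,p)\in J_i$, or no $x\in S_w$ has $d(p,x)\in J_i$. We say that $w$ is \emph{tight at $p$} if $|\En_w(p)|=1$ and every $x\in S_w$ satisfies $\min\{d(x,p),d(p,x)\}\le D$.

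A \emph{token} of a window $W$ is a pair $(w,x)$, where $w$ is a gate of $W$ and $x\in S_w$. Let $w^-$ be the parent of $w$ in the tree of gates of $W$. A token $(w^-,b)$ is a \emph{parent} of the token $(w,c)$ if $d(b,c)\le D$ and there is a \emph{witness} $p\in T_w$ such that both $w$ and $w^-$ are tight at $p$, and
\[
\tau_w(p)>3D,\qquad \En_w(p)=\{c\},\qquad \En_{w^-}(p)=\{b\},\qquad d(b,p)>2\rho_1.
\]

\begin{lemma}\label{lem:parent}
Every token has at most one parent.
\end{lemma}

\begin{proof}
Suppose that $(w,c)$ has parents $(w^-,b_1)$ and $(w^-,b_2)$, where $b_1\ne b_2$, with witnesses $p_1,p_2$. We have $d(b_1,p_2)\le d(b_1,c)+d(c,p_2)\le2D$. By \eqref{eq:mono}, $\tau_{w^-}(p_2)>3D$, so $d(p_2,b_1)>D$. Tightness gives $d(b_1,p_2)\le D$. Since $b_1\notin\En_{w^-}(p_2)$, in fact $d(b_1,p_2)\le\rho_1$.

A shortest path from $b_1$ to $p_2$ contains some $z_2\in S_w$. Both $d(b_1,z_2)$ and $d(z_2,p_2)$ are at most $\rho_1$, so $z_2\ne c$. If $d(z_2,p_1)\le D$, then $d(z_2,p_1)\le\rho_1$ because $\En_w(p_1)=\{c\}$. This would give $d(b_1,p_1)\le2\rho_1$, which is false. By tightness, $d(p_1,z_2)\le D$.

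Symmetrically, some $z_1\in S_w$ has $d(z_1,p_1)\le\rho_1$ and $d(p_2,z_1)\le D$. Following $z_1,p_1,z_2,p_2,z_1$ gives $\tau_w(p_1)\le2D+2\rho_1\le3D$, a contradiction.
\end{proof}

A \emph{phase} $\theta\in[0,1)$ for $W$ determines a radius $R_{w,c}\in[0,1)$ for every token of $W$. If $(w,c)$ has no parent, its radius is $\theta$. If its parent is $(w^-,b)$, then
\begin{equation}\label{eq:inherit}
R_{w,c}\equiv R_{w^-,b}-d(b,c)\pmod 1.
\end{equation}
The phase is \emph{admissible} if
\begin{equation}\label{eq:pad}
|d(x,c)-R_{w,x}|>4\rho_1\,\mu(W,W')^2
\end{equation}
for every token $(w,x)$ of $W$, every window $W'$ equal to or below $W$, and every token $(w',c)$ of $W'$.

Each radius is a shift of $\theta$ modulo $1$, and each window has at most $tN$ tokens. By \eqref{eq:kraft}, the inadmissible phases have measure at most $(tN)^2\cdot8\rho_1\cdot2=1/2$. Under a uniformly random admissible phase, every radius therefore has density at most $2$.

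\begin{algorithm}[htbp]
\caption{Random edge removal in a graph of treewidth $2k+2$}\label{alg:tw}
Separate random choices are independent.
\begin{description}
\item{Step 1.} Remove every edge of length greater than $\rho_k$.
\item{Step 2.} For each window root $u$, pick $\sigma\in[0,1)$ uniformly. For all $x\in S_u$ and integers $j\ge0$, cut around $x$ with radius $\sigma+j$ in $C_u$.
\item{Step 3.} For each corridor $Q$, sample a $1$-bounded quasipartition $\Pi$ of $X_Q$ by Theorem~\ref{thm:pw}. For each edge $(a,b)\notin\Pi$ of $X_Q$, remove $(a,b)$ from $G$ if present. In addition, for each window root $u$ with parent in $Q$ and $a,b\in S_u$, remove $\Out(C_u;a,R)$, where $R\in[0,d(a,b))$ is uniform.
\item{Step 4.} For each gate $w$, pick $R_w\in[0,N]$ uniformly. Cut around every $x\in S_w$ with radius $R_w$ in $C_w$.
\item{Step 5.} For each window $W$, with root $u$, pick an admissible phase uniformly. Each token $(w,x)$ of $W$ removes every edge $(p,q)\in\Out(C_w;x,R_{w,x})$, unless one of the following holds:
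\begin{description}
\item{(a)} $\tau_u(p)\le3D$.
\item{(b)} Some gate $w'$ of $W$, below $w$ and outside its scope, has $p\in T_{w'}$, and $\En_{w'}(p)$ or $\Ex_{w'}(p)$ is empty.
\item{(c)} For some $i\in\{2,\dots,k+1\}$ and some window $W'$ strictly below $W$ with $\mu(W,W')\ge2^{-M_i}$, a gate $w'$ of $W'$ has $p\in T_{w'}$, misses $J_i$ at $p$, and has $R_{w'}\le\rho_{i-1}$.
\end{description}
\item{Step 6.} Repeat Step 5 with all edges reversed. Levels, parents and phases are defined anew for the reversed graph. The radii $R_w$ are kept.
\end{description}
\end{algorithm}

\subsection{Surviving paths have small span}

Let $u$ be a window root and $x\in S_u$. By Step 2, every surviving path from $a$ to $b$ in $C_u$ satisfies
\begin{equation}\label{eq:periodic}
d(x,b)\le d(x,a)+1\qquad\text{and}\qquad d(a,x)\le d(b,x)+1.
\end{equation}
In particular, its span is at most $1$ if it starts or ends in $S_u$. Its span is at most $3D+2$ if it contains a vertex $p$ with $\tau_u(p)\le3D$.

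The next lemma finds an edge at which a path leaves a set, in a way that is visible at all the separators above that edge.

\begin{lemma}\label{lem:cross}
Let $P$ be a path in $C_w$ from $x\in S_w$ to $y$, and let $Z$ be a set containing $x$ but not $y$. Then $P$ has an edge $(p,q)$ with $p\in Z$, $q\notin Z$ and the following property. For every $v\in T_w$ with $p\in T_v$ and $y\notin T_v$, the last vertex of $S_v$ before $p$ on $P$ is in $Z$, and the first vertex of $S_v$ after $p$ on $P$ is not in $Z$.
\end{lemma}

\begin{proof}
A \emph{$v$-segment} is a maximal nonempty run of vertices of $P$ in $T_v$, together with the preceding vertex and, if there is one, the following vertex. Call a subpath \emph{crossing} if it starts in $Z$ and ends outside $Z$. Splitting $P$ at its vertices in $S_w$ gives $w$-segments, and one of them is crossing.

Given a crossing $v$-segment, split it at $v$ if $v$ is an internal vertex, and keep a crossing part. The result is either a single edge with both ends in $S_v\cup\{v\}$, or a $v'$-segment for a child $v'$ of $v$. Continue until a single edge $(p,q)$ remains. Every $v\in T_w$ with $p\in T_v$ was visited in this process, so the $v$-segment containing $p$ is crossing.
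\end{proof}

Fix a window $W$ with root $u$. Call a path \emph{good} if it survives and all its vertices $p$ satisfy $\tau_u(p)>3D$.

\begin{lemma}\label{lem:good}
For every gate $w$ of $W$ the following hold.
\begin{description}
\item{(i)} Let $P$ be a good path in $C_w$ from $x\in S_w$ to $y\in S_w\cup W$. Suppose that every gate $w'$ of $W$ below $w$ with $y\in T_{w'}$ is in the scope of $w$. Then $d(x,y)\le1$.
\item{(ii)} Every good path in $C_w$ that starts or ends in $S_w$ has span at most $D$.
\end{description}
\end{lemma}

\begin{proof}
We use induction from the bottom of the tree of gates, simultaneously for $G$ and for its reverse.

(i) Put $R=R_{w,x}$ and suppose that $d(x,y)>R$. Apply Lemma~\ref{lem:cross} to $Z=\{z:d(x,z)\le R\}$. The resulting edge $e=(p,q)$ lies in $\Out(C_w;x,R)$ but was not removed. Since $P$ is good, exception (b) or (c) holds for some gate $w'$. Let $W'$ be its window and put $\mu=\mu(W,W')$.

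In both cases $y\notin T_{w'}$. So $P$ has a subpath in $C_{w'}$ that runs from some $c\in S_{w'}\cap Z$, through $p$, to some $c'\in S_{w'}\setminus Z$. We have $R-\ell(e)<d(x,p)\le R$, and $\ell(e)\le\rho_k$ by Step 1. Together with \eqref{eq:pad}, this gives
\begin{equation}\label{eq:far}
d(c,p)>4\rho_1\mu^2-\rho_k,\qquad d(p,c')>4\rho_1\mu^2.
\end{equation}

In case (b) we have $\mu=1$, so both distances exceed $\rho_1$. Both are at most $D$, by (ii) for $w'$. Thus $c\in\En_{w'}(p)$ and $c'\in\Ex_{w'}(p)$, contradicting (b).

In case (c), both distances are at most $R_{w'}\le\rho_{i-1}$ by Step 4. If $i\le k$, then $\rho_1\mu^2\ge\rho_i$, so both exceed $\rho_i$ by \eqref{eq:far}. Hence both lie in $J_i$, and this is also true if $i=k+1$. This contradicts (c).

(ii) By symmetry, assume that the path starts at $x\in S_w$. If it ends in $T_{u'}$ for a window root $u'$ with parent in $W$, discard the part after its last vertex in $S_{u'}$. That part has span at most $1$ by \eqref{eq:periodic}. The remaining path ends at some $y\in S_w\cup W$, and it suffices to show that $d(x,y)\le D-1$. If $y\in S_w$, this follows from (i).

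Otherwise, let $w=w_1,\dots,w_m$ be the gates of $W$, from $w$ downwards, with $y\in T_{w_i}$. Let $a_i$ be the last vertex of the path in $S_{w_i}$. The part after $a_i$ lies in $C_{w_i}$. By (i), $d(x,a_1)\le1$ and $d(a_m,y)\le1$.

Suppose that $i<j$ and all gates strictly between $w_i$ and $w_j$ have smaller level than $w_i$. The vertex $a_j$ is a proper ancestor of $w_j$. So any gate $w'$ strictly below $w_i$ with $a_j\in T_{w'}$ is one of these intermediate gates, and lies in the scope of $w_i$. By (i) for $w_i$ we get $d(a_i,a_j)\le1$. Lemma~\ref{lem:levels} now gives $d(a_1,a_m)\le D-3$.
\end{proof}

\begin{lemma}\label{lem:span}
Every surviving path has span at most $(t+2)D$.
\end{lemma}

\begin{proof}
Let the top vertex of the path lie in the corridor $Q$ of the window $W$. If the path is not good for $W$, its span is at most $3D+2$. Otherwise, let $v$ be the lowest vertex of $Q$, and split the path at its vertices in $S_v\cup\{v\}$. There are at most $t+2$ pieces, and we show that each has span at most $D$.

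Suppose that a piece meets $T_w$ for a child $w\in W$ of $v$. Then $w$ is a gate, and the piece lies in $C_w$ and has an end in $S_w$. So Lemma~\ref{lem:good}(ii) applies.

Any other piece contains a vertex of $Q$, and its vertices outside $Q$ lie in sets $T_{u'}$ for window roots $u'$ with parent in $Q$. Two consecutive vertices $a,b$ of $Q$ on the piece are joined by an edge or through one such $T_{u'}$. By Step 3, $(a,b)\in\Pi$. Since $\Pi$ is transitive and $1$-bounded, and distances in $X_Q$ are at least those in $G$, the part between the first and last vertices of $Q$ has span at most $1$. Each of the two remaining parts has span at most $1$ by \eqref{eq:periodic}.
\end{proof}

\subsection{The probability of removing an edge}

\begin{lemma}\label{lem:prob}
Algorithm~\ref{alg:tw} removes each edge $e$ with probability
\[
O(t^8)\left(\frac{\log n}{\Lambda}+\frac{N^3}{\rho_k}\right)\ell(e).
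\]
\end{lemma}

\begin{proof}
We say that an operation \emph{costs} $\kappa$ if it removes $e=(p,q)$ with probability at most $\kappa\ell(e)$. Step 1 costs $1/\rho_k$, and from now on we assume that $\ell(e)\le\rho_k$.

For each window, Step 2 costs $O(t)$. So does Step 4, since there are at most $N$ gates and their radii have density $1/N$. In Step 3, a pair $(a,b)$ is outside $\Pi$ with probability $O(t^6)d(a,b)$, and its ball then removes $e$ with probability at most $\ell(e)/d(a,b)$. At most $t^2$ pairs per window concern $e$, so Step 3 costs $O(t^8)$ per window. By symmetry it remains to analyze Step 5.

By exception (a), only windows whose root $u$ has $p\in T_u$ and $\tau_u(p)>3D$ matter. By \eqref{eq:mono}, these are consecutive windows on the branch of $p$. Any window costs at most $2tN$, and we use this bound for the lowest one.

Let $W$ be any of the others. Then $p$ lies in $T_{u'}$ for the root $u'$ of the next window, and $\tau_{u'}(p)>3D$. The gates $w$ of $W$ with $e\in C_w$ are exactly those with $p\in T_w$. List them from top to bottom as $w_1,\dots,w_m$. They all have $\tau_{w_j}(p)>3D$. If one of them misses some range $J_i$ at $p$, choose such an $i$ and call it the \emph{type} of $W$. Otherwise call $W$ \emph{crowded}.

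\smallskip
\emph{Case 1: crowded windows.}
Each $S_{w_j}$ contains, for each of the $k$ ranges, a vertex whose distance to $p$ is in the range and a vertex whose distance from $p$ is in the range. As $\tau_{w_j}(p)>3D$, these $2k$ vertices are distinct, none is in $\En_{w_j}(p)\cup\Ex_{w_j}(p)$, and the latter two sets are disjoint. Since $|S_{w_j}|\le2k+2$, the gate $w_j$ is tight at $p$ whenever both sets are nonempty.

Let $j^*$ be the last index for which one of the two sets is empty, or $0$ if there is none. By exception (b), a token at $w_j$ with $j\le j^*$ can remove $e$ only if $w_{j^*}$ is in the scope of $w_j$. There are at most $t+1$ such gates, so these tokens cost at most $2t(t+1)$ in total.

Now suppose that a token $(w_j,x)$ with $j>j^*$ removes $e$, and put $R=R_{w_j,x}$. Then
\begin{equation}\label{eq:hit}
d(x,p)\le R<d(x,p)+\ell(e).
\end{equation}
Take a shortest path from $x$ to $p$. Let $c_j=x$, and for $j<i\le m$ let $c_i$ be its last vertex in $S_{w_i}$. For $j\le i\le m$ we have $d(x,c_i)\le R$, and hence $d(x,c_i)<R-4\rho_1$ by \eqref{eq:pad}. By \eqref{eq:hit} it follows that $3\rho_1<d(c_i,p)\le1$. Since $w_i$ is tight, $\En_{w_i}(p)=\{c_i\}$.

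Thus, for $j<i\le m$, the vertex $p$ witnesses that $(w_{i-1},c_{i-1})$ is the parent of $(w_i,c_i)$. Summing \eqref{eq:inherit} along the shortest path gives $R_{w_m,c_m}\equiv R-d(x,c_m)\pmod1$. By \eqref{eq:hit},
\[
R_{w_m,c_m}\in\bigl[d(c_m,p),\,d(c_m,p)+\ell(e)\bigr)\pmod 1.
\]
Here $c_m$ is the unique element of $\En_{w_m}(p)$, so this event does not depend on the token. All tokens with $j>j^*$ together therefore cost at most $2$. A crowded window costs $O(t^2)$.

\smallskip
\emph{Case 2: windows of type $i$.}
Call such a window $W$ \emph{covered} if at least $m_i$ windows $W'$ of type $i$ lie strictly below it and have $\mu(W,W')\ge2^{-M_i}$. Each of them has a gate $w'$ that triggers exception (c), for all tokens of $W$, if $R_{w'}\le\rho_{i-1}$. These radii are independent of each other and of the phase of $W$. So a covered window costs at most
\[
2tN\,(1-\rho_{i-1}/N)^{m_i}\le2tNe^{-N}\le2t.
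\]

Among the windows of type $i$ whose roots $u$ have $\log|T_u|$ in a given interval of length $M_i$, all but the lowest $m_i$ are covered. So at most $m_i(1+(\log n)/M_i)$ windows of type $i$ are uncovered. We have $Nm_i\le N^3/\rho_k$ and $Nm_i/M_i\le1/N\le1/\Lambda$. Hence they cost at most
\[
2tNm_i\left(1+\frac{\log n}{M_i}\right)\le2t\left(\frac{N^3}{\rho_k}+\frac{\log n}{\Lambda}\right).
\]
Summing over the $k$ types, and over the at most $1+(\log n)/\Lambda$ windows for the other costs, proves the lemma.
\end{proof}

We can now prove the main result of this section.

\begin{proof}[Proof of Theorem \ref{thm:tw}]
If $\log^{(k+1)}n<108+24\log t$, the bound $O(t\log n)$ of \cite{MSS} suffices. Otherwise let $\Lambda$ be the largest integer with
\[
\rho_1^{-6}=2^{12\Lambda+42}t^{12}\le\log^{(k)}n.
\]
Then $\frac1{24}\log^{(k+1)}n\le\Lambda\le\log\log n$.

For $2\le i\le k$ we have $\log\rho_i^{-1}=\log\rho_1^{-1}+2N^4/\rho_{i-1}\le\rho_{i-1}^{-3}$, and so $\log\rho_i^{-6}\le\rho_{i-1}^{-6}$. By induction, $\rho_k^{-6}\le\log n$. Therefore
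\[
N^3/\rho_k\le\rho_k^{-3}\le\sqrt{\log n}=O\bigl((\log n)/\Lambda\bigr).
\]
By Lemma~\ref{lem:prob}, each edge $e$ is removed with probability $O(t^8\log n/\Lambda)\ell(e)$. By Lemma~\ref{lem:span}, surviving paths have span $O(t^3)$. The theorem follows by rescaling.
\end{proof}

\section{Embeddings and lower bounds}

In this section we treat random embeddings, and show that the preceding bounds are optimal.

\subsection{Upper bounds}

\begin{theorem}\label{thm:ultra}
Every $n$-vertex directed graph of treewidth $t$ admits a random quasiultrametric with distortion $O(t\log n)$.
\end{theorem}

\begin{proof}
As in \cite{MSS}, recursively delete separators of size at most $t+1$ that halve the sizes of the components. Let $G_x$ be the component in which $x$ is deleted. Each edge lies in at most $(t+1)(1+\log n)$ of the graphs $G_x$. Each path lies in $G_x$ for one of its own vertices $x$.

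Pick $z\in[0,1)$ uniformly and put $R_i=2^{i+z}$ for $i\in\mathbb Z$. Let $w(e)$ be the maximum of $\ell(e)$ and of all $R_i$ such that $e\in\Out(G_x;x,R_i)\cup\In(G_x;x,R_i)$ for some $x$. Define
\[
d^*(a,b)=4\min_P\max_{e\in P}w(e),
\]
where $P$ ranges over the paths from $a$ to $b$, and $d^*(a,a)=0$. This is a quasiultrametric.

Let $P$ be a path from $a$ to $b$, and choose $x\in P$ with $P\subseteq G_x$. If $x\ne b$, some $R_i$ lies in $[d(x,b)/2,d(x,b))$, so an edge of $P$ has $w(e)\ge d(x,b)/2$. The same holds for $d(a,x)$. Hence $d^*(a,b)\ge d(a,b)$.

For any interval $I\subseteq[0,\infty)$, the expected sum of the $R_i$ that lie in $I$ is $|I|/\ln2$. Each $x$ with $e\in G_x$ therefore contributes at most $2\ell(e)/\ln 2$ to $\mathbb E[w(e)]$, and $\mathbb E[w(e)]=O(t\log n)\ell(e)$. Summing along a shortest path bounds $\mathbb E[d^*(a,b)]$.
\end{proof}

As in the metric case \cite{Bartal}, distortion $\Omega(\log n)$ is needed already for a directed path with unit lengths. For each integer $1\le h<n$, any $h$ consecutive edges include one with $d^*\ge h$, so the values of the edges sum to $\Omega(n\log n)$.

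\subsection{Lower bounds}

Our examples are acyclic, and have edges of two kinds: \emph{hops}, of positive length, and \emph{links}, of length zero. Where positive lengths are required, the links receive a sufficiently small length. Adding the reverse of each edge with a sufficiently large length makes all distances finite, and changes none of the distances used.

\begin{theorem}\label{thm:lower}
For every fixed $k\ge1$ we have $\beta(2k+1,n)=\Omega(\log n/\log^{(k+1)}n)$. For $k=1$ this holds for planar acyclic graphs.
\end{theorem}

A \emph{network} is an acyclic graph of links and of hops of length $1$, in which every path from the tail of a hop to the head of a hop contains a hop. It is \emph{$(L,c)$-hard} if every set of hops whose removal leaves only paths of span less than $L$ contains at least a fraction $c$ of the hops. A single hop is $(1,1)$-hard.

We use two operations. The \emph{$M$-subdivision} replaces each hop by a directed path of $M$ hops, with a link between consecutive hops. The \emph{substitution} $G\circ H$ replaces each hop $(p,q)$ of $G$ by a copy of $H$. It adds links from $p$ to the tails of all hops of the copy, and from the heads of all these hops to $q$. Both operations produce networks.

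\begin{lemma}\label{lem:ops}
Let $G$ be $(L,c)$-hard and let $H$ be $(L,c')$-hard. The $M$-subdivision of $G$ is $(LM,c/M)$-hard and has the same treewidth as $G$. The network $G\circ H$ is $(L,1-(1-c)(1-c'))$-hard and has treewidth at most $\max\{\tw(G),\tw(H)+2\}$.
\end{lemma}

\begin{proof}
Subdivision multiplies distances between old vertices by $M$. Given a removal that leaves only spans less than $LM$, consider the old hops that lost at least one new hop. Removing them from $G$ leaves only spans less than $L$, so they form at least a fraction $c$ of the old hops. Subdividing edges preserves treewidth.

In $G\circ H$, the distance from $p$ to $q$ through their copy is exactly $1$. So distances between vertices of $G$ are unchanged. Distances within a copy are unchanged because no path can leave it and return. Consider a removal that leaves only spans less than $L$. If any hop of a copy survives, then its $p$ still reaches its $q$. By hardness of $G$, at most a fraction $1-c$ of the copies have a surviving hop. By hardness of $H$, at most a fraction $1-c'$ of the hops survive in each copy.

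For the treewidth, add $p$ and $q$ to all bags of a decomposition of the copy, and attach it to a bag of $G$ containing $p$ and $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $P_1,\dots,P_k\ge2$ be integers, and put $L_j=P_1\cdots P_j$ and $L_0=1$. Let $H_0$ be a single hop. Let $K_j$ be the $P_j$-subdivision of $H_{j-1}$, and let
\[
H_j=(\cdots((K_j\circ K_j)\circ K_j)\cdots)\circ K_j,
\]
with $2P_j$ factors. Since $(1-1/(2P_j))^{2P_j}\le1/2$, Lemma~\ref{lem:ops} shows inductively that $H_j$ is $(L_j,1/2)$-hard and has treewidth at most $2j+1$. The graph $H_1$ is planar, since each copy of the path $K_1$ can be drawn with $p$ above it and $q$ below it.

The number of hops of $H_j$ is $s_j=(s_{j-1}P_j)^{2P_j}$. Subdivision does not increase the bound on the ratio of vertices to hops, and the repeated substitution at most doubles it. So $H_j$ has at most $2^{j+1}s_j$ vertices. With $\lambda_j=(\log s_j)/L_j$, we have $\lambda_0=0$ and
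\[
\lambda_j=2\lambda_{j-1}+\frac{2\log P_j}{L_{j-1}}.
\]

Write $a_j=\log^{(j)}n$ and choose
\[
P_j=\lceil a_{k+1-j}\rceil\quad(j<k),\qquad P_k=\left\lfloor\frac{a_1}{2^{k+3}a_{k+1}L_{k-1}}\right\rfloor.
\]
For large $n$, all $P_j$ are at least $2$, and $\log P_j\le a_{k+2-j}+1$. Thus $\lambda_1\le4a_{k+1}$. For $j\ge2$ we get $\log P_j\le2L_{j-1}$, and so $\lambda_j\le2\lambda_{j-1}+4$. It follows that $\lambda_k\le2^{k+2}a_{k+1}$ and $\log s_k\le a_1/2$. Hence $H_k$ has at most $n$ vertices for large $n$, while $L_k=\Omega(a_1/a_{k+1})$.

Put $r=L_k/2$, and consider an $r$-bounded $\beta$-Lipschitz random quasipartition $\Pi$ with $\beta\le L_k$. If the links are short enough, then with probability at least $1/2$ they all belong to $\Pi$. In that event, transitivity and hardness imply that at least half of the hops are outside $\Pi$. Each hop is outside $\Pi$ with probability at most $\beta/r$. So $\beta/r\ge1/4$, that is, $\beta\ge L_k/8$.
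\end{proof}

When all scales must be handled at once, the iterated logarithm disappears. A \emph{0-1 quasimetric} is the indicator function of the complement of a quasipartition. A nonnegative combination $\phi$ of these has distortion $\alpha$ if $d\le\phi\le\alpha d$.

\begin{theorem}\label{thm:gap}
For every $m\ge1$ there is a planar acyclic graph of treewidth at most $3$, on $n=2^{m+2}-2$ vertices, for which every nonnegative combination of 0-1 quasimetrics has distortion at least $\frac12\log n$.
\end{theorem}

\begin{proof}
Let $G_0$ be a single hop of length $1$, and call its ends a \emph{demand pair}. To obtain $G_{j+1}$, replace each hop $(p,q)$ of $G_j$ by a hop $(p,q')$, a link $(q',p')$ and a hop $(p',q)$. Both new hops have length $2^{-j-1}$. Also add new vertices $s,s'$, the links
\[
(s,p),\quad(s,p'),\quad(q',s'),\quad(q,s'),
\]
and the demand pair $(s,s')$.

The replacement graph, with the edge $pq$ added, is a subdivision of $K_4$. So $G_m$ is planar and has treewidth at most $3$. It is acyclic and has $2^{m+2}-2$ vertices.

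Since $s$ is a source and $s'$ is a sink, the replacement preserves all old distances. The only edge leaving the tail of a hop is that hop, so $d(s,s')=2^{-j-1}$. Each round thus adds demand pairs of total distance $1/2$. The set $\mathcal D$ of demand pairs of $G_m$ has total distance $1+m/2$, while the hops have total length $1$.

Let $x$ be a 0-1 quasimetric that vanishes on the links. In each replacement,
\[
x(p,q)\le\max\{x(p,q'),x(p',q)\},\qquad x(s,s')\le\min\{x(p,q'),x(p',q)\}.
\]
Therefore $x(p,q)+x(s,s')\le x(p,q')+x(p',q)$. Summing over all replacements shows that the sum of $x$ over $\mathcal D$ is at most its sum over the hops of $G_m$. Consequently every 0-1 quasimetric satisfies
\begin{equation}\label{eq:valid}
\sum_{(a,b)\in\mathcal D}x(a,b)\le\sum_{e\text{ hop}}x(e)+|\mathcal D|\sum_{e\text{ link}}x(e),
\end{equation}
since this is trivial if $x$ is nonzero on a link. By linearity, \eqref{eq:valid} holds for nonnegative combinations. Distortion $\alpha$ then implies $\alpha\ge1+m/2>\frac12\log n$. As the last inequality is strict, the bound persists for sufficiently small positive link lengths.
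\end{proof}

\section{Applications to directed cut problems}

We now translate these results to two cut problems. In both, the input is a directed graph with edge capacities $c(e)$ and a set of ordered terminal pairs. A set of edges \emph{separates} a pair $(a,b)$ if it meets every path from $a$ to $b$.

\paragraph*{Directed Multicut}
The goal is to find an edge set of minimum capacity that separates all pairs. The standard LP minimizes $\sum_ec(e)\ell(e)$ over lengths under which every pair is at distance at least $1$.

\begin{corollary}
For every fixed $t\ge3$, the largest integrality gap of Directed Multicut on $n$-vertex graphs of treewidth at most $t$ is $\Theta(\log n/\log^{(\lceil t/2\rceil)}n)$. There is a randomized polynomial-time algorithm with expected approximation ratio of this order.
\end{corollary}

\begin{proof}
Solve the LP, and increase the lengths slightly to make them positive. Apply Theorem~\ref{thm:tw} with $r=1/2$, and output the edges outside the quasipartition. They separate all pairs, and their expected capacity is within the stated factor of the LP value.

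For fixed $t$, a tree decomposition can be found in linear time \cite{Bodlaender}. Bad walks and chains are found by reachability computations, and parents by trying every witness. The inadmissible phases form a union of polynomially many intervals. So the algorithm runs in polynomial time.

For the lower bound, take $H_k$ with $k=\lceil t/2\rceil-1$. Give the hops capacity $1$ and the links capacity $s_k$, and take as terminals all pairs at finite distance at least $L_k$. The LP has a solution of value $s_k/L_k$. By hardness, every multicut has capacity at least $s_k/2$.
\end{proof}

\paragraph*{Directed Non-Bipartite Sparsest-Cut}
Here the pairs carry demands, and the goal is to minimize the ratio of the capacity of an edge set to the demand that it separates. The LP minimizes the ratio of $\sum_ec(e)\ell(e)$ to the demand-weighted sum of the distances of the pairs. Its integrality gap is the \emph{flow-cut gap}.

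\begin{corollary}
For every fixed $t\ge3$, the largest flow-cut gap of an $n$-vertex directed graph of treewidth at most $t$ is $\Theta(\log n)$. The lower bound holds for planar acyclic graphs.
\end{corollary}

\begin{proof}
The upper bound $O(t\log n)$ is Theorem 2 of \cite{AF}. For the lower bound, take $G_m$ with unit demands on $\mathcal D$, capacity $1$ on the hops, and capacity $|\mathcal D|$ on the links. Given an edge set, apply \eqref{eq:valid} to the indicator of non-reachability after its removal. This shows that its capacity is at least the demand that it separates, so the optimum is at least $1$. The lengths of $G_m$ give an LP solution of value $1/(1+m/2)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF}
An, S., Filtser, A.: Directed low diameter decomposition for structured digraphs.
arXiv:2606.31560 (2026)

\bibitem{Bartal}
Bartal, Y.: Probabilistic approximation of metric spaces and its algorithmic applications.
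In: FOCS, pp. 184--193 (1996)

\bibitem{Bodlaender}
Bodlaender, H.L.: A linear-time algorithm for finding tree-decompositions of small treewidth.
SIAM Journal on Computing \textbf{25}(6), 1305--1317 (1996)

\bibitem{CK}
Chuzhoy, J., Khanna, S.: Polynomial flow-cut gaps and hardness of directed cut problems.
Journal of the ACM \textbf{56}(2), 6 (2009)

\bibitem{Colcombet}
Colcombet, T.: A combinatorial theorem for trees.
In: ICALP (2007)

\bibitem{DSW}
Debgupta, S., Skutella, M., Warode, P.: Cut conditions, integrality, and obstructions for directed multiflows.
arXiv:2611.12330 (2026)

\bibitem{padded}
Filtser, A., Friedrich, T., Issac, D., Kumar, N., Le, H., Mallek, N., Zeif, Z.: Optimal padded decomposition for bounded treewidth graphs.
TheoretiCS (2025)

\bibitem{GNRS}
Gupta, A., Newman, I., Rabinovich, Y., Sinclair, A.: Cuts, trees and $\ell_1$-embeddings of graphs.
Combinatorica \textbf{24}(2), 233--269 (2004)

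\bibitem{KS}
Kawarabayashi, K., Sidiropoulos, A.: Embeddings of planar quasimetrics into directed $\ell_1$ and polylogarithmic approximation for directed sparsest-cut.
In: FOCS (2021). arXiv:2111.07974

\bibitem{MSS}
M\'emoli, F., Sidiropoulos, A., Sridhar, V.: Quasimetric embeddings and their applications.
In: ICALP (2016); Algorithmica (2018). arXiv:1608.01396

\bibitem{OpenAI}
OpenAI: Planar graph metrics embed into $L_1$ with constant distortion; $L_1$ embeddings of graphs of bounded treewidth.
Preprints, github.com/openai/math (2026)

\bibitem{SSS}
Salmasi, A., Sidiropoulos, A., Sridhar, V.: On constant multi-commodity flow-cut gaps for families of directed minor-free graphs.
In: SODA (2019). arXiv:1711.01370

\bibitem{Simon}
Simon, I.: Factorization forests of finite height.
Theoretical Computer Science \textbf{72}(1), 65--94 (1990)

\end{thebibliography}

\end{document}
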